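\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\E}{\mathbb E}
\begin{document}

\title{Small Cohomology and the Monodromy of $\ell$-adic Sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mathcal F$ be a semisimple lisse $\overline{\mathbb Q}_\ell$-sheaf on an open subset of a smooth projective curve $X$. Suppose the identity component of its monodromy group has an irreducible constituent $V$ of large dimension $n$. We prove that $\dim H^1(X,j_*\mathcal F)\geq n^{1/4}$, unless $V$ is a tensor representation of classical groups of degree at most $7$, or a standard representation tensored with one of bounded dimension. The characteristic and the ramification are arbitrary. For rigid sheaves, $V$ has degree at most $3$. For tame sheaves we obtain the inequality with the optimal exponent $2/3$ and the optimal degree $2$. Wild ramification produces new exceptions: in every characteristic $p\geq7$ we construct infinitely many rigid sheaves whose monodromy is the symmetric or exterior square of a special linear group.

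\noindent{\bf Key words:} $\ell$-adic sheaf, rigid sheaf, monodromy group, wild ramification.

\noindent{\bf Mathematics Subject Classification:} 14F20, 14H30, 11T23.
\end{abstract}

\section*{Introduction}

Let $X$ be a smooth connected projective curve of genus $g_X$ over an algebraically closed field of characteristic $p\geq0$. Let $j:X-S\hookrightarrow X$ be the complement of a finite set, and fix a prime $\ell\neq p$. For a lisse $\overline{\mathbb Q}_\ell$-sheaf $\mathcal F$ on $X-S$, put
$$h(\mathcal F)=\dim H^1(X,j_*\mathcal F).$$
An irreducible $\mathcal F$ is \emph{rigid} if only finitely many sheaves share its determinant and its local monodromy. By Katz \cite[5.0.2]{K3} and Fu \cite[0.1, 0.2]{Fu}, this is equivalent to $h(\mathcal End(\mathcal F))=2g_X$, and in rank greater than one it forces $g_X\leq1$. So rigidity says that a certain cohomology group is small. We ask what this implies about the monodromy group of $\mathcal F$, that is, the Zariski closure of the image of the fundamental group.

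The answer is known for special families. Beukers and Heckman \cite{BH} determine the groups of regular hypergeometric equations. Katz \cite{K2} treats the irregular ones, and the corresponding sheaves for large $p$. In small characteristic there are results of Katz \cite{K1} on Kloosterman sheaves, of \v Such \cite{Su} on Airy sheaves, and of Katz and Tiep \cite{KT} on hypergeometric sheaves. Dettweiler and Reiter \cite{DR} and Jakob \cite{J} study rigid objects with group $G_2$. These works depend on a special form of the local monodromy, or on small rank. Our main theorem applies to every semisimple sheaf.

Let $\mathcal F$ be semisimple. A \emph{connected constituent} of $\mathcal F$ is an irreducible submodule $V$ of its stalk under the identity component of the monodromy group. Let $\mathfrak g\subset\End(V)$ be the image of the derived Lie algebra of that group. We call a simple Lie algebra \emph{classical} if it is $\mathfrak{sl}_m$, $\mathfrak{sp}_m$ or $\mathfrak{so}_m$ with $m\geq100$. Its defining representation and the dual of that representation are called \emph{standard}. We say that $V$ has \emph{degree at most $d$} if all simple factors of $\mathfrak g$ are classical and $V$ occurs in a tensor product of at most $d$ standard representations of these factors.

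\begin{theorem}\label{main}
There are absolute constants $c>0$ and $n_0$ with the following property. Let $\mathcal F$ be a semisimple lisse $\overline{\mathbb Q}_\ell$-sheaf on $X-S$, and let $V$ be a connected constituent of dimension $n\geq n_0$. Suppose $V$ is not the tensor product of a standard representation of one classical factor with a representation of the other factors of dimension at most $n_0$.

(i) Either $V$ has degree at most $7$, or $h(\mathcal F)\geq n^{1/4}$.

(ii) If $\mathcal F$ is tame, then either $V$ has degree at most $2$, or $h(\mathcal F)\geq cn^{2/3}$.
\end{theorem}

The constants do not depend on $p$, $\ell$, $X$ or $S$. We do not make them explicit.

\begin{corollary}\label{rigid}
Let $\mathcal F$ be an irreducible rigid sheaf, in any characteristic and with any ramification. Every connected constituent of $\mathcal F$ of dimension $n\geq\max(n_0,17)$ has degree at most $3$. In particular, $\dim\mathfrak g\geq n^{2/3}/3$.
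\end{corollary}

For tame sheaves the same argument leaves only the standard representations, in agreement with the hypergeometric case. One might expect this to persist for wild sheaves. It does not.

\begin{theorem}\label{examples}
Let $p\geq7$, let $q>1$ be a power of $p$, and let $\mathcal F$ be the Fourier transform of the Artin--Schreier sheaf $\mathcal L_{\psi(x^{q+1}+x^3)}$, a lisse sheaf of rank $q$ on $\mathbb A^1$. The monodromy group of $\mathcal F$ contains $\mathrm{SL}_q$, and both $\mathrm{Sym}^2\mathcal F$ and $\wedge^2\mathcal F$ are irreducible and rigid.
\end{theorem}

The sheaf $\mathcal End(\mathrm{Sym}^2\mathcal F)$ then has $h=0$ and a constituent of degree $4$. So the best possible degree in Theorem \ref{main} (i) lies between $4$ and $7$, and in Corollary \ref{rigid} it is $2$ or $3$. We do not determine these two numbers. In Theorem \ref{main} (ii), both the degree and the exponent are optimal (Remark \ref{sharp}).

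If $\mathcal F$ is the direct image of the constant sheaf under a finite cover, $h(\mathcal F)$ is twice the genus of the cover. The conjecture of Guralnick and Thompson \cite{GT}, whose proof over $\mathbb C$ was completed by Frohardt and Magaard \cite{FM}, restricts the finite monodromy groups of covers of bounded genus. Theorem \ref{main} is a counterpart for groups of positive dimension. From that subject we take the idea of combining Scott's inequality \cite{Sc} with Hurwitz's lower bound $1/42$ for the area of a hyperbolic orbifold.

Our method is as follows. We encode the ramification in a measure on a maximal compact subgroup of the monodromy group, and we compare the character of $V$ with powers of the standard character. The main difficulty is that the area of a wild orbifold can be arbitrarily small, as for the quotients of Deligne--Lusztig curves used in \cite{Gr}. We overcome it by using the sixth moment of the trace to bound the order of the inertia groups.

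Theorem \ref{main} is proved in \S\S 1--4, and Theorem \ref{examples} in \S 5. We first deduce the corollary.

\begin{proof}[Proof of Corollary \ref{rigid}]
Let $V$ have highest weight $\lambda$. The submodule $V'\subset\End(V)$ of highest weight $\lambda+\lambda^*$ is a connected constituent of $\mathcal End(\mathcal F)$. It has dimension at least $n$ and the same Lie algebra $\mathfrak g$, and no classical factor acts on it through a standard representation. By Fu's theorem, $h(\mathcal End(\mathcal F))\leq2<n^{1/4}$. So $V'$ has degree at most $7$. From the highest weights we see that its degree is then twice that of $V$. Hence $V$ has degree at most $3$, and $n\leq m^3$ for the largest $m$ that occurs.
\end{proof}

\section{Proof of Theorem \ref{main}}

We deduce Theorem \ref{main} from Lemmas \ref{area}, \ref{char} and \ref{wild}, which are proved in the next three sections. Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. The letters $c,C$ denote positive constants which may change from line to line.

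Let $G$ be a reductive group, not necessarily connected, and let $K$ be a maximal compact subgroup. Let $\rho:\pi_1(X-S)\to G$ be a continuous homomorphism with Zariski dense image. For a representation $R$ of $G$, write $\tr_R$ for its character and $h(R)$ for $h$ of the associated sheaf. Put $\chi=2-2g_X\leq2$. Haar measures have mass $1$.

For $s\in S$, let $I_s\supset P_s$ be the inertia and wild inertia groups. Let $I_s^u$ be the upper ramification filtration, with $I_s^u=I_s$ for $-1<u\leq0$. The group $\rho(P_s)$ is finite and $I_s/P_s$ is procyclic. So the Zariski closure of $\rho(I_s)$ is $H_s\times\exp(\mathbb CN_s)$, where $N_s$ is nilpotent and the identity component of $H_s$ is a torus. The Jacobson--Morozov theorem, applied to $N_s$ in the centralizer of $H_s$, gives a homomorphism $H_s\times\mathrm{SL}_2\to G$.

Let $L_s$ be the product of a maximal compact subgroup of $H_s$ and the circle $\{\mathrm{diag}(t,t^{-1}):|t|=1\}$. After conjugation, $L_s$ maps to $K$. Let $\nu_s$ be the probability measure on $L_s$ with density $1+\mathrm{Re}\,t$, and use the same name for its image on $K$. The number of irreducible summands of an $\mathrm{SL}_2$-module is the sum of the multiplicities of the weights $0$ and $1$. Hence for any representation $R$ of $H_s\times\mathrm{SL}_2$,
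\begin{equation}\label{inv}
\dim R^{I_s}=\int\tr_R\,d\nu_s.
\end{equation}
Put $\nu_{s,u}=\nu_s$ for $-1<u\leq0$, and let $\nu_{s,u}$ be the uniform measure on $\rho(I_s^u)$ for $u>0$. Let $\mu$ be the restriction of $\sum_s\int_{-1}^\infty\nu_{s,u}\,du$ to $K-\{1\}$. It is a finite measure. For a continuous class function $\varphi$ on $K$, define
$$\Lambda(\varphi)=\int\big(\varphi(1)-\varphi\big)\,d\mu-\chi\varphi(1).$$
The Grothendieck--Ogg--Shafarevich formula \cite[2.3]{K1} and Poincar\'e duality \cite{D} give
\begin{equation}\label{gos}
\Lambda(\tr_R)=h(R)-2\dim R^G.
\end{equation}
So if $\varphi$ is a nonnegative linear combination of characters, we have Scott's inequality
\begin{equation}\label{scott}
\Lambda(\varphi)\geq-2\int_K\varphi,
\end{equation}
where the integral is for the Haar measure.

If $\varphi\leq\varphi'$ and $\varphi(1)=\varphi'(1)$, then $\Lambda(\varphi)\geq\Lambda(\varphi')$. A subgroup of finite index in $G$ defines a cover of $X$, and thus has its own functional $\Lambda$. By (\ref{gos}) and the Peter--Weyl theorem, $\Lambda$ is preserved by induction of class functions from such a subgroup. It is also preserved by inflation from a quotient of $G$.

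Let $\mathfrak a\neq0$ be a $G$-stable semisimple ideal of $\mathrm{Lie}(G)$. For $g\in K$, let $d_{\mathfrak a}(g)$ be the operator norm of $\Ad(g)-1$ on $\mathfrak a$, for an invariant Hermitian form. Define the \emph{area}
$$\alpha(\mathfrak a)=\mu(d_{\mathfrak a}>0)-\chi=-\chi+\sum_{s\in S}\int_{-1}^\infty\Big(1-\frac1{|\Ad_{\mathfrak a}\,\rho(I_s^u)|}\Big)du.$$

\begin{lemma}\label{area}
(i) We have $\alpha(\mathfrak a)>0$. If $\Ad_{\mathfrak a}\,\rho$ is tame, then $\alpha(\mathfrak a)\geq1/42$. In general, $\alpha(\mathfrak a)$ is bounded below by a positive number depending only on $\dim\mathfrak a$.

(ii) For $0<r\leq1/100$, we have $\mu(0<d_{\mathfrak a}\leq r)\leq4\mu(r<d_{\mathfrak a}\leq14r)$.

(iii) For every $\delta>0$ there is $r>0$, depending only on $\delta$, such that $\alpha(\mathfrak a)\geq\delta$ implies $\mu(d_{\mathfrak a}>r)\geq\chi+\delta/2$.
\end{lemma}

Now let $\mathcal F$ and $V$ be as in Theorem \ref{main}. Take for $G$ the stabilizer of the isomorphism class of $V$ in the monodromy group, and form $\mu$ and $\Lambda$ on the corresponding cover of $X$. The group $K$ has a projective unitary action on $V$. Put
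$$z(g)=|\tr(g\,|\,V)|/n.$$
Let $\widetilde V$ be the $V$-isotypic part of the stalk. The representation induced from $\widetilde V$ is a direct summand of the stalk, and $|\tr_{\widetilde V}|\leq z\dim\widetilde V$. So (\ref{gos}) gives
\begin{equation}\label{hz}
h(\mathcal F)\geq n\Lambda(z).
\end{equation}

Write $\mathfrak g=\bigoplus\mathfrak g_i$ with $\mathfrak g_i$ simple, and $V=\bigotimes V_i$. The group $K$ permutes the factors. Let $K_i$ be the stabilizer of $i$. Put $z_i(g)=|\tr(g\,|\,V_i)|/\dim V_i$ for $g\in K_i$, and $z_i(g)=(\dim V_i)^{-1/2}$ for $g\notin K_i$. A cycle of $g$ of length $l$ through $i$ contributes the factor $|\tr(g^l\,|\,V_i)|$ to $|\tr(g\,|\,V)|$. Hence $z\leq\prod z_i$.

Suppose $\mathfrak g_i$ is classical, with defining representation $W_i$ of dimension $m_i$. Let $K_i'\subset K_i$ consist of the elements which act on $\mathfrak g_i$ as conjugation by an operator on $W_i$. It has index at most $2$, and it equals $K_i$ except possibly for $\mathfrak{sl}_m$. The operator can be taken unitary, and it is unique up to a scalar. Put
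$$x_i(g)=|\tr(g\,|\,W_i)|^2/m_i^2\quad(g\in K_i'),\qquad x_i(g)=0\quad(g\notin K_i').$$
If $O$ is the orbit of $i$ and $k>0$, then $\sum_{i'\in O}x_{i'}^k$ is $1/[K_i:K_i']$ times the function induced from $x_i^k$ on $K_i'$. By classical invariant theory, $\int_Kx_i^k\leq15m_i^{-2k}$ for $k=1,2,3$.

If $g\in K_i'$ has eigenvalues $t_a$ on $W_i$, then
\begin{equation}\label{supp}
1-x_i(g)=\frac1{2m_i^2}\sum_{a,b}|t_a-t_b|^2\geq\frac{\max|t_a-t_b|^2}{4m_i}.
\end{equation}
So for $\mathfrak a=\bigoplus_{i'\in O}\mathfrak g_{i'}$, we have $\max_{i'\in O}(1-x_{i'})\geq d_{\mathfrak a}^2/4m_i$ on all of $K$.

We define $\deg V_i$ from the highest weight. For $\mathfrak{sl}_m$ and the weight $\sum a_k\omega_k$, it is $\sum a_k\min(k,m-k)$. For $\mathfrak{sp}_m$ or $\mathfrak{so}_m$ and the weight $(\lambda_1,\lambda_2,\ldots)$, it is $\sum|\lambda_k|$. For $d\leq7$, the module $V$ has degree at most $d$ exactly when all factors are classical and $\sum\deg V_i\leq d$. Weyl's dimension formula gives
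\begin{equation}\label{weyl}
\dim V_i\geq c\,m_i^{\min(\deg V_i,14)}.
\end{equation}
Put $\theta_i=\frac12\deg V_i$ if $\deg V_i\leq2$, and $\theta_i=\frac9{20}\min(\deg V_i,14)$ otherwise.

\begin{lemma}\label{char}
(i) There is an absolute constant $C_0$ such that for every classical factor with $m_i\geq C_0$,
$$z_i\leq F_i^{\theta_i},\qquad\hbox{where }F_i=x_i+C_0(1-x_i)/m_i.$$

(ii) Given $M$ and $r>0$, there is a nonincreasing function $\epsilon(w)<1$ of $w\geq2$, tending to $0$, with the following property. If $\dim\mathfrak g_i\leq M$, and if $g\notin K_i$ or $d_{\mathfrak g_i}(g)\geq r$, then $z_i(g)\leq\epsilon(\dim V_i)$.
\end{lemma}

The next lemma replaces Hurwitz's bound in the wild case.

\begin{lemma}\label{wild}
Suppose $G\subset\mathrm{PGL}_m$ has Lie algebra $\mathfrak{sl}_m$, $\mathfrak{sp}_m$ or $\mathfrak{so}_m$, and let $x=|\tr|^2/m^2$. Then $m^6\Lambda(x^{7/2})\to\infty$ as $m\to\infty$, uniformly in $p$, $\ell$, $X$, $S$ and $\rho$.
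\end{lemma}

We also need an elementary comparison.

\begin{lemma}\label{compare}
Let $f:K\to[0,1]$ be a continuous class function with $f(1)=1$ and $\Lambda(f)\geq-\eta$. Let $A\subset K-\{1\}$ satisfy $\mu(A)\geq\chi+\delta/2$. Suppose
$$z\leq f-\kappa f1_A+\varepsilon(1-f),$$
where $\eta,\kappa,\varepsilon\geq0$ and $\kappa+\varepsilon\leq1$. Then $\Lambda(z)\geq\kappa\delta/2-2\varepsilon-\eta$.
\end{lemma}

\begin{proof}
We have $1-z\geq(1-\varepsilon-\kappa)(1-f)+\kappa1_A$. Integrate against $\mu$ and use $\chi\leq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose (i) or (ii) is false. Choose a sequence of examples whose $t$-th term violates it for $n_0=t$ and $c=1/t$. All limits refer to this sequence, and we pass to subsequences freely. In each step we find a lower bound for $\Lambda(z)$, which contradicts (\ref{hz}) and the choice of the sequence.

\medskip
\emph{Step 1. For fixed $M$, the product of the $\dim V_i$ over the factors with $\dim\mathfrak g_i\leq M$ is bounded.}

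Otherwise there is $w$ such that the number $l$ of these factors with $\dim V_i=w$ is positive, and $\max(l,w)\to\infty$. These $l$ factors are permuted by $K$. Take $\delta$ and $r$ from Lemma \ref{area} (i) and (iii) for ideals of dimension at most $M$. Let $\beta$ be a continuous function with values in $[0,1]$, equal to $1$ on $[0,r/2]$ and to $0$ on $[r,\infty)$. Put $b_i=\beta(d_{\mathfrak g_i})$ on $K_i$ and $b_i=0$ elsewhere. Let $b$ be the mean of the $b_i$ over our $l$ factors.

The sum of the $b_i$ over an orbit is induced from $K_i$. Lemma \ref{area}, applied on the corresponding cover, gives $\Lambda(b)\geq\delta/2l$. Let $\epsilon=\epsilon(w)$ be given by Lemma \ref{char} (ii) for $r/2$. By convexity,
$$z\leq\epsilon^{l(1-b)}\leq b+\epsilon^l(1-b).$$
So $\Lambda(z)\geq(1-\epsilon^l)\delta/2l-2\epsilon^l$. Since $l\epsilon^l\to0$ and $l\leq\log_2n$, we get $\Lambda(z)\geq c/\log n$, a contradiction.

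\medskip
List the numbers $m_i$ of the classical factors in decreasing order, each repeated $\lfloor\deg V_i\rfloor$ times, as $m(1)\geq m(2)\geq\cdots$. Complete the list by zeros. In each of the next three steps we suppose that $a=m(e)$ tends to infinity for a certain $e\geq2$. Let $\Sigma$ be the set of classical factors with $m_i\geq a$. Put
$$\Theta=\sum_{i\in\Sigma}\theta_i\geq1,\qquad f=\frac1\Theta\sum_{i\in\Sigma}\theta_ix_i,\qquad\tau=\frac{C_0}a,\qquad F=f+\tau(1-f).$$
By Lemma \ref{char} (i) and the inequality of arithmetic and geometric means,
$$z\leq\Pi\prod_{i\notin\Sigma}z_i,\qquad\hbox{where }\Pi=\prod_{i\in\Sigma}F_i^{\theta_i}\leq F^\Theta.$$
By (\ref{scott}) and convexity,
\begin{equation}\label{scottf}
\Lambda(f^k)\geq-30a^{-2k}\qquad(k=1,2,3).
\end{equation}

\emph{Step 2. If $m(2)\to\infty$, then for fixed $M$ there is eventually no factor of dimension at most $M$.}

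Otherwise let $\mathfrak a$ be the sum of these factors. Its dimension is bounded by Step 1. By Lemma \ref{area}, there are fixed $\delta,r>0$ such that $A=\{d_{\mathfrak a}>r\}$ has $\mu(A)\geq\chi+\delta/2$. By Lemma \ref{char} (ii), there is a fixed $\kappa\in(0,1)$ with
$$z\leq F(1-\kappa1_A)\leq f-\kappa f1_A+\tau(1-f).$$
Lemma \ref{compare} gives $\Lambda(z)\geq\kappa\delta/2-o(1)$, a contradiction.

\medskip
\emph{Step 3. In case (ii), $m(3)$ is bounded.}

Suppose $a=m(3)\to\infty$. Then $\Theta\geq5/4$. Put $\phi=\Pi^{1/5}$. We have $z\leq F\phi$ and $\phi\leq F^{1/4}$, so that $1-\phi\geq(1-f)/8$. Where $f\geq16\tau$, this gives $\tau(1-f)\leq f(1-\phi)/2$. Elsewhere $\phi\leq(17\tau)^{1/4}$. In both cases
$$z\leq f-\tfrac12f(1-\phi)+3\tau^{5/4}(1-f).$$
Let $\mathfrak a$ be the sum of an orbit of factors with $m_i=a$. For these factors $\phi\leq F_i^{1/10}$, so $1-\phi\geq d_{\mathfrak a}^2/80a$ by (\ref{supp}). Since $\rho$ is tame, we can apply Lemma \ref{area} (iii) with $\delta=1/42$. Lemma \ref{compare}, with $A=\{d_{\mathfrak a}>r\}$ and $\kappa=r^2/160a$, gives $\Lambda(z)\geq c/a$. By (\ref{weyl}), $n\geq ca^3$. So $h(\mathcal F)\geq cn^{2/3}$, a contradiction.

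\medskip
\emph{Step 4. In case (i), $m(8)$ is bounded.}

Suppose $a=m(8)\to\infty$. Let $d=\sum_{i\in\Sigma}\deg V_i\geq8$. Then $\Theta\geq18/5$. Put $B=\Lambda(f^{7/2})$. We have $f^{7/2}\leq\Theta^{-1}\sum\theta_ix_i^{7/2}$. Apply Lemma \ref{wild} to each orbit in $\Sigma$, on the cover defined by $K_i'$. Every orbit makes a positive contribution, and some orbit has $m_i=a$. Hence
\begin{equation}\label{B}
\Theta a^6B\to\infty.
\end{equation}
Let $U=\{f<36\tau\}$. Outside $U$ we have $\log F\leq(1-\tau/f)\log f\leq\frac{35}{36}\log f$, and therefore $z\leq f^{7/2}$. So $\Lambda(z)\geq B-\int_Uz\,d\mu$. We shall prove
\begin{equation}\label{err}
\int_Uz\,d\mu=o(B).
\end{equation}
This suffices. Indeed, if $d<14$ then $\Theta$ is bounded and $n\geq ca^8$. If $d\geq14$ then $\Theta=O(\log n)$ and $n\geq ca^{14}$. In both cases (\ref{B}) gives $nB/n^{1/4}\to\infty$.

Note that $\mu(U)\leq2(B+2)$. If $d\geq14$, then $\Theta\geq6.3$, so $\Theta(37\tau)^\Theta=o(a^{-6})$. Since $z\leq(37\tau)^\Theta$ on $U$, (\ref{err}) follows.

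Suppose $d<14$. Now $\Sigma$ has boundedly many elements, and $a^{-6}=o(B)$. For $i\in\Sigma$ and $k\geq1$, put
$$t_{i,k}(g)=\big(m_i^2x_i(g^k)\big)^{1/2k}\leq m_i^{1/k},\qquad t_i=\max\big(1,\sup_kt_{i,k}\big).$$
We claim that $|\tr(g\,|\,V_i)|\leq Ct_i(g)^{\deg V_i}$ for $g\in K_i$. Realize $V_i$ in a tensor product of $\deg V_i$ copies of $W_i$ and $W_i^*$. On this space, the trace of $g$ composed with a permutation of like factors has the absolute value of a product of traces $\tr(g^k\,|\,W_i)$, with the exponents $k$ adding up to $\deg V_i$. (If $g\notin K_i'$, then $g$ exchanges $W_i$ and $W_i^*$, and all the exponents are even.) Young symmetrizers cut out the sum of $V_i$ and boundedly many modules of smaller degree. The claim follows by induction on the degree.

Applying the claim to $g^l$ for each cycle of $g$ of length $l$, we get
$$z\leq C\prod_{i\in\Sigma}(t_i/m_i)^{\deg V_i}\leq C\max_{i\in\Sigma}(t_i/m_i)^8.$$
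For $k\geq4$ we have $(t_{i,k}/m_i)^8\leq a^{-6}$. So it remains to prove
\begin{equation}\label{err2}
\int_U(t_{i,k}/m_i)^8d\mu=o(B)\qquad(k=1,2,3).
\end{equation}
By (\ref{scottf}), $\int(f^3-f^{7/2})\,d\mu=B-\Lambda(f^3)\leq2B$. On $U$ we have $(t_{i,1}/m_i)^8=x_i^4\leq C\tau(f^3-f^{7/2})$. This proves (\ref{err2}) for $k=1$.

Let $\varphi:K\to[0,1]$ be a continuous class function with $1-\varphi\leq C(1-f)$. Considering $f\leq1/2$ and $f>1/2$ separately, we see that $1-\varphi1_{K-U}\leq1-f^{7/2}+C'(f^3-f^{7/2})$. Hence
\begin{equation}\label{test}
\Lambda(\varphi)+\int_U\varphi\,d\mu\leq CB.
\end{equation}
Fix $i\in\Sigma$ and $k\in\{2,3\}$, and write $m=m_i$. Let $R$ be the representation induced from $\End(W_i)$ on $K_i'$. Its dimension is $O(m^2)$, and $y=\tr_R/\dim R$ is the mean of the $x_{i'}$ over the orbit of $i$. By (\ref{test}) for $\varphi=y^k$, and by (\ref{gos}),
$$h(R^{\otimes k})\leq C(Bm^{2k}+1).$$
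So $|\Lambda(\tr_{R'})|\leq C(Bm^{2k}+1)$ for every subrepresentation $R'$ of $R^{\otimes k}$. The function $g\mapsto\tr_R(g^k)$ is an alternating sum of $k$ such characters. Moreover $1-y(g^k)\leq k^2(1-y(g))$, because $1-y(g)$ is proportional to the squared Hilbert--Schmidt norm of $g-1$ on $R$. So (\ref{test}) applies to $\varphi(g)=y(g^k)$, and it gives
$$\int_U(t_{i,k}/m)^{2k}d\mu\leq Cm^{2-2k}\int_Uy(g^k)\,d\mu\leq C(B+m^{-2k}).$$
Since $t_{i,k}\leq m^{1/k}$, the integral in (\ref{err2}) is at most $Cm^{-2}(B+m^{-4})$ for $k=2$, and at most $Cm^{-4/3}(B+m^{-6})$ for $k=3$. Both are $o(B)$. This completes Step 4.

\medskip
We may now assume that $m(1),\ldots,m(e)$ tend to infinity and that $m(e+1)$ is bounded, where $0\leq e\leq7$ in case (i) and $0\leq e\leq2$ in case (ii). The factors not accounted for by $m(1),\ldots,m(e)$ have bounded dimension. If $e\leq1$, Step 1 shows that $n$ is bounded or that $V$ has the form excluded in the statement. If $e\geq2$, Step 2 shows that $V$ has degree at most $e$. Each conclusion contradicts the choice of the sequence.
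\end{proof}

\begin{remark}\label{sharp}
Let $\mathcal G$ be a tame hypergeometric sheaf of rank $m$ whose monodromy group contains $\mathrm{SL}_m$. Then $h(\mathcal End(\mathcal G))=0$, so degree $2$ must be allowed in (ii).

For the exponent, take a complex elliptic curve minus two points, with fundamental group $\langle a,b,c_1,c_2\mid[a,b]c_1c_2\rangle$. Define a representation into $\mathrm{SL}_m(\mathbb Z_\ell)$ as follows. Send $a$ to a generator of a Zariski dense subgroup of the diagonal torus, and send $b$ to $1$. Send $c_1,c_2$ to mutually inverse transvections with all off-diagonal entries nonzero. The image is Zariski dense, and the third exterior power has rank $\binom m3$ and $h=2\binom{m-2}2$.
\end{remark}

\section{Proof of Lemma \ref{area}}

We replace $G$ by its image in $\mathrm{Aut}(\mathfrak a)$, and we write $d$ and $\alpha$ for $d_{\mathfrak a}$ and $\alpha(\mathfrak a)$.

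(i) Suppose first that all $\rho(I_s)$ are finite. The image of $\rho$ is a compact $\ell$-adic Lie group, so it has a torsion free open normal subgroup. This defines a Galois cover $Y\to X$ with ramification groups $\rho(I_s^u)$, over which $\rho$ is unramified. The Riemann--Hurwitz formula gives $2g_Y-2=\alpha\deg(Y/X)$. The image of $\pi_1(Y)$ is not abelian, so $g_Y\geq2$ and $\alpha>0$.

Suppose next that some $\rho(I_s)$ is infinite, so that $\nu_s(\{1\})=0$. Let $y=\frac12(1+\tr_{\mathfrak a}/\dim\mathfrak a)$. It takes values in $[0,1]$, and $1-y$ is comparable to the squared distance from $1$. By (\ref{scott}), for every $k\geq1$,
$$\alpha\geq\int y^kd\nu_s-2\int_Ky^k.$$
As $k\to\infty$, the first integral is at least $ck^{-\dim L_s/2}$ and the second is $O(k^{-\dim\mathfrak a/2})$. Since $\dim L_s\leq\mathrm{rank}\,\mathfrak a+1<\dim\mathfrak a$, we get $\alpha>0$.

In the tame case $\alpha=2g_X-2+\sum(1-1/e_s)$ with $e_s\in\{1,2,\ldots,\infty\}$. A positive number of this form is at least $1/42$.

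In general, choose a finite subgroup $\Gamma\subset H_s$ which contains $\rho(P_s)$ and meets every component. By Jordan's theorem, the irreducible representations of $\Gamma$ have dimension at most $J$, where $J$ depends only on $\dim\mathfrak a$. Each positive jump of the filtration $\rho(I_s^u)$ is the break of an irreducible representation of $\rho(P_s)$. The sum of its distinct $I_s$-conjugates has dimension at most $J$, and it extends to $I_s$. By the Hasse--Arf theorem, the jump lies in $\frac1{J!}\mathbb Z$.

So $J!(\alpha+\chi)$ is a finite sum of terms $1-1/e$ with $e\in\{2,\ldots,\infty\}$. The set of such sums is well ordered, since each term is at least $1/2$ and the terms form a well ordered set. Hence a sum which exceeds $J!\chi$ exceeds it by at least a constant depending only on $J$. (Only $\chi=0$ and $\chi=2$ need be considered.)

(ii) It suffices to treat each measure $\nu=\nu_{s,u}$. Let $L$ be the group $L_s$ or $\rho(I_s^u)$ which carries it, and let $A=\{g\in L:d(g)\leq r\}$. We may assume that $d(g)>0$ for some $g\in A$. The largest argument $\beta$ of an eigenvalue of $\Ad(g)$ lies in $(0,2r]$. Choose an even $k$ with $8r\leq k\beta\leq12r$. Then $7r\leq d(g^k)\leq12r$.

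If $u>0$ or $N_s=0$, the image of $\nu$ is a Haar measure, and we conclude from $g^kA\subset\{r<d\leq14r\}$. Otherwise an element of $L$ with circle coordinate $t$ has the eigenvalue $t^2$ on $N_s$. So $A$ falls into two parts, on which $t$ is close to $1$ and to $-1$. Let $A'$ be the part of larger Haar measure, and let $b\in A'$. The set $g^kb^{-1}A'$ lies in $\{r<d\leq14r\}$, and $\nu$ has density at least $1$ on it. Since the density is at most $2$ everywhere, $\nu(A)\leq4\nu(g^kb^{-1}A')$.

(iii) By (ii), $\mu(0<d\leq r)\leq\frac45\mu(0<d\leq14r)$. Iterating, we get $\mu(d>r)\geq(1-\varepsilon)(\alpha+\chi)$, where $\varepsilon$ depends only on $r$ and tends to $0$ with $r$. So $\mu(d>r)-\chi\geq(1-\varepsilon)\delta-2\varepsilon$. \qed

\section{Proof of Lemma \ref{char}}

We drop the index $i$, so that $\mathfrak g$ is simple. If $g$ moves the factor, both assertions follow from the definition of $z_i$ and from (\ref{weyl}). So suppose $g$ acts on $V$.

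Let $u$ be a Haar random element of the compact connected group of $\mathfrak g$. Write $g_u=u^{-1}gu$, and let $\E$ denote the mean. If $v$ is a unit highest weight vector, Schur's lemma gives
\begin{equation}\label{coef}
z(g)=|\E\langle g_uv,v\rangle|\leq\E|\langle g_uv,v\rangle|.
\end{equation}
An outer automorphism is conjugate to one which acts on a compact maximal torus $T$ by a diagram automorphism $\sigma\neq1$. It permutes the weight spaces, so only the weights fixed by $\sigma$ contribute to its trace. These are the weights trivial on the torus $T'=\{\sigma(t)t^{-1}\}\neq1$. So if $g$ is outer,
\begin{equation}\label{outer}
z(g)\leq\dim V^{T'}/\dim V\leq\int_{T'}z.
\end{equation}

\begin{proof}[Proof of Lemma \ref{char} (ii)]
We may fix $\mathfrak g$. If $g$ acts nontrivially on $\mathfrak g$, it is not scalar on $V$, so $z(g)<1$. By compactness, it remains to show that $z\to0$ uniformly on $\{d\geq r\}$ as $\dim V\to\infty$.

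We may assume that the coefficient $a$ of a fixed fundamental weight $\omega$ in the highest weight tends to infinity. Highest weight matrix coefficients are multiplicative in the weight. So for inner $g$, (\ref{coef}) gives $z(g)\leq\E|\langle g_uv_\omega,v_\omega\rangle|^a$. The function $|\langle g_uv_\omega,v_\omega\rangle|^2$ of $u$ is real analytic and at most $1$. It is identically $1$ only if $g$ acts trivially on the flag variety of $\omega$, that is, if $d(g)=0$. So the bound decreases to $0$, uniformly on $\{d\geq r\}$ by Dini's theorem. For outer $g$, use (\ref{outer}) and dominated convergence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{char} (i)]
Let $m$ be large. Suppose first that $g\in K_i'$. We represent $g$ by an element of $\mathrm U(m)$, $\mathrm{USp}(m)$ or $\mathrm O(m)$. We shall prove
\begin{equation}\label{goal}
z(g)\leq\big(x+5(1-x)/m\big)^\theta.
\end{equation}
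This is clear in degree $1$.

The vector $v$ is a tensor product of vectors $e_1\wedge\cdots\wedge e_k$, with the $e_l$ orthonormal and, in the presence of an invariant form, spanning an isotropic subspace. (For spin weights, this holds for $v\otimes v$.) Complementary principal minors of a unitary matrix have the same absolute value. Hence
$$|\langle g_uv,v\rangle|=\prod_b|\Delta_b(g_u)|^{a_b},\qquad\sum_ba_bk_b=\deg V,$$
where $\Delta_b$ is a principal minor of size $k_b\leq m/2$, and $a_b\geq1/2$.

For a minor of size $k$, let $Q$ be the orthogonal projection onto the span of its basis vectors $e_1,\ldots,e_k$. Hadamard's inequality gives $|\Delta(g_u)|\leq\prod_l\|Qg_ue_l\|$. Each $\|Qg_ue_l\|^2$ has the same distribution as $Y=\|Qg_ue_1\|^2$. By (\ref{coef}) and H\"older's inequality, for one of the sizes $k=k_b$ we have
\begin{equation}\label{holder}
z(g)\leq\E Y^t,\qquad t=\tfrac12\deg V\geq k/4.
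\end{equation}

Put $Z=1-Y$. We claim that
\begin{equation}\label{moments}
\E Z\geq(1-x)\Big(1-\frac{k+2}{m-2}\Big),\qquad\E Z^2\leq4(1-x)^2.
\end{equation}
The traceless matrices form a multiplicity free module whose components have dimension at least $m^2/3$. By Schur orthogonality, a traceless matrix $A$ satisfies $\E\langle A_ue_1,e_1\rangle=0$ and $\E|\langle A_ue_1,e_1\rangle|^2\leq3\,\tr(A^*A)/m^2$. Take $A=g-\tr(g)/m$, so that $\tr(A^*A)=m(1-x)$. Then $\xi=|\langle g_ue_1,e_1\rangle|^2$ has mean between $x$ and $x+3(1-x)/m$.

The vectors $e_2,\ldots,e_k$ lie in an irreducible module for the stabilizer of $e_1$, which is orthogonal to $e_1$ and has dimension at least $m-2$. So $\E|\langle g_ue_1,e_l\rangle|^2\leq(1-\E\xi)/(m-2)$ for $2\leq l\leq k$. This proves the first inequality. For the second, note that $Z\leq\langle(A^*A)_ue_1,e_1\rangle$. The right side has mean $1-x$, and variance at most $3\,\tr((A^*A)^2)/m^2\leq3(1-x)^2$.

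In degree $2$ we have $t=1$ and $k\leq2$, so (\ref{goal}) follows from (\ref{moments}). Suppose $\deg V\geq3$. Then $1<\theta\leq6.3$ and $t\geq\theta+0.15$. Put $\eta=10^{-4}$.

Assume $1-x\leq\eta$, and let $t'=\min(t,20)$. If $t\leq20$ then $k\leq80$, and in any case $k\leq m/2$. So (\ref{moments}) gives $t'\E Z\geq(\theta+0.1)(1-x)$. Hence
$$\E Y^t\leq1-t'\E Z+200\,\E Z^2\leq1-\theta(1-x)\leq x^\theta.$$

Assume $1-x>\eta$. We use concentration of measure \cite[Theorem 5.17]{M}: a $1$-Lipschitz function on $\mathrm{SU}(m)$, $\mathrm{USp}(m)$ or $\mathrm{SO}(m)$, for the Hilbert--Schmidt metric, differs from its mean by more than $y$ with probability at most $2e^{-cmy^2}$. The function $\sqrt Y$ of $u$ is $2$-Lipschitz. So for $1\leq t'\leq t$,
$$\E Y^t\leq\E Y^{t'}\leq\big(\sqrt{\E Y}+C\sqrt{t'/m}\big)^{2t'}.$$
We bound $\E Y$ by (\ref{moments}), and distinguish three cases.
\begin{itemize}
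\item If $k\leq80$, take $t'=\theta+1/8$. The bound is $(\sqrt x+Cm^{-1/2})^{2t'}$.
\item If $80<k\leq\sqrt m$, take $t'=20$. The bound is $(\sqrt x+Cm^{-1/4})^{40}$.
\item If $k>\sqrt m$, take $t'=\sqrt m/4$. Since $\E Y\leq1-\eta/3$, the bound is $e^{-c\sqrt m}$.
\end{itemize}
In each case, for any fixed $\varepsilon>0$,
$$\E Y^t\leq(1+\varepsilon)x^{\theta+1/8}+C_\varepsilon m^{-\theta-1/8}.$$
Choose $\varepsilon$ with $(1+\varepsilon)(1-\eta)^{1/8}\leq1$. For large $m$ the right side is at most $x^\theta+(\eta/m)^\theta$. This proves (\ref{goal}).

Finally suppose $g\notin K_i'$, so that $\mathfrak g=\mathfrak{sl}_m$. The torus $T'$ is the identity component of the group of diagonal matrices in $\mathrm{SU}(m)$ with $t_l=t_{m+1-l}$ for all $l$. Counting relations among the entries gives $\int_{T'}|\tr|^{14}\leq Cm^7$. By (\ref{outer}), (\ref{goal}) and H\"older's inequality, $z(g)\leq(C/m)^\theta$. This is the assertion, since $x(g)=0$.
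\end{proof}

\section{Proof of Lemma \ref{wild}}

Suppose there is a sequence of examples with $m\to\infty$ and $\Lambda(x^{7/2})\leq Cm^{-6}$. Let $W=\mathbb C^m$, and let $d$ and $\alpha$ refer to the ideal $\mathrm{Lie}(G)$, on which $G$ acts faithfully. We first show that $\alpha$ is very small. We then bound the inertia groups, and deduce that $\alpha$ cannot be so small.

By (\ref{scott}), $\Lambda(x^3)\geq-30m^{-6}$. Subtracting, we get
\begin{equation}\label{six}
\int x^3(1-x)\,d\mu=O(m^{-6}).
\end{equation}
Let $r=1/100$. A ratio of two eigenvalues of $g$ on $W$ is an eigenvalue of $\Ad(g)$, or a ratio of two such. So $d\leq14r$ implies $x>1/2$. By (\ref{supp}), $d>r$ implies $1-x\geq r^2/4m$. Lemma \ref{area} (ii) and (\ref{six}) now give
\begin{equation}\label{near}
\mu(x>1/2)\leq5\mu(x>1/2,\ d>r)=O(m^{-5}).
\end{equation}
It follows that
\begin{equation}\label{small}
\alpha=\Lambda(x^{7/2})+\int x^{7/2}d\mu=O(m^{-5}).
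\end{equation}
By (\ref{scott}) again, $\int|\tr|^{2k}d\mu\leq\alpha m^{2k}+30=O(1)$ for $k=1,2$. The measure $\nu_s$ has mass $1/|\rho(I_s)|$ at the identity. So by (\ref{inv}),
\begin{equation}\label{free}
\dim\big(\End(W)^{\otimes k}\big)^{I_s}=\frac{m^{2k}}{|\rho(I_s)|}+O(1)\qquad(k=1,2).
\end{equation}
At a tame point, the left side is at least $m$ for $k=1$, since it is the dimension of the commutant of one matrix. So $|\rho(I_s)|\leq2m$ at every tame point.

\begin{lemma}\label{inertia}
Choose a point $s$ in each example, and put $I=\rho(I_s)$ and $P=\rho(P_s)$. Suppose $|I|\geq cm^4$, where $I$ may be infinite. Then $|I|=O(m^4)$ and $|P|=O(m^2)$.
\end{lemma}

\begin{proof}
By (\ref{free}), the number $M=\dim\End_I(\End(W))$ is bounded. Choose a maximal chain $P=Q_0\supset Q_1\supset\cdots\supset1$ of normal subgroups of $I$, and put $A_t=\End(W)^{Q_t}$. These form an increasing chain of direct summands of the $I$-module $\End(W)$, so at most $M$ of them are distinct. The group $I$ acts on $A_0$ through a procyclic group, so $\dim A_0\leq M$. After passing to a subsequence, we can therefore choose $t$ so that $\dim A_t$ is bounded and the dimension of $A=A_{t+1}$ tends to infinity.

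Let $\phi$ be the character of $L_s$ on $A$. Since $\phi(g)$ is the mean of $|\tr(gh)|^2$ over $h\in Q_{t+1}$, we have $\phi\geq0$.

The quotient $Q_t/Q_{t+1}$ is an irreducible $\mathbb F_p[I]$-module. The $p$-group $P$ acts trivially on it, so $I$ acts through a cyclic group. Let $I'\supset P$ be the kernel of this action, and let $D=[I:I']$. Each nontrivial character of $Q_t/Q_{t+1}$ has exactly $D$ conjugates under $I$.

Let $\Omega$ be the set of characters of $Q_t/Q_{t+1}$ which occur in $A$. It contains a nontrivial character and has at most $M$ orbits, so $D\leq|\Omega|\leq MD$. Since $\phi\geq0$, no character has larger multiplicity in $A$ than the trivial one, whose multiplicity is $\dim A_t$. Thus
$$D\leq\dim A=O(D),\qquad D\to\infty,\qquad D\leq m^2.$$

Let $L'\subset L_s$ be the subgroup of index $D$ corresponding to $I'$. Applying (\ref{inv}) to $R\otimes\mathbb C[I/I']$ gives $\int_{L'}\tr_R\,d\nu_s=\dim R^{I'}/D$. The group $I'$ preserves each of the $|\Omega|$ eigenspaces in $A$, and $A^{I'}\subset A_0$. Hence
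$$\int_{L'}\phi\,|\tr|^2d\nu_s\geq\frac{|\Omega|}D\geq1,\qquad\int_{L'}\phi\,d\nu_s\leq\frac MD,\qquad\int\phi^2d\nu_s\leq M.$$
We estimate three parts of the first integral.
\begin{itemize}
\item The elements with $|\tr|^2\leq\sqrt D$ contribute at most $M/\sqrt D$.
\item By (\ref{six}), the integral of $|\tr|^6$ over $\{x\leq1/2\}$ is bounded. So by the Cauchy--Schwarz inequality, the elements with $|\tr|^2>\sqrt D$ and $x\leq1/2$ contribute $O(D^{-1/4})$.
\item The elements with $x>1/2$ and nontrivial image in $K$ contribute $O(m^4\cdot m^{-5})$, by (\ref{near}).
\end{itemize}
All three tend to $0$. The remaining elements map to the identity, and they contribute $m^2\dim A/|I|$. So $|I|=O(m^2D)=O(m^4)$, and $|P|\leq|I|/D=O(m^2)$.
\end{proof}

We now examine the Riemann--Hurwitz formula, as in Stichtenoth's work on large automorphism groups \cite{St}. Write $\alpha=\sum a_s-\chi$, where $a_s=\int_{-1}^\infty(1-1/|\rho(I_s^u)|)\,du$. We discard the points at which $\rho$ is unramified, so that $a_s\geq1/2$. By Lemma \ref{inertia}, every $\rho(I_s)$ is finite of order $O(m^4)$.

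By (\ref{small}) and Lemma \ref{area} (i), there is a wild point $s$. Write $I=\rho(I_s)=P\rtimes T$ with $T$ cyclic, and let $\sigma$ be the Swan conductor of $\mathrm{Ind}_T^I1$. It is a positive integer. The restriction of $\mathrm{Ind}_T^I1$ to $P$ is the regular representation, so
\begin{equation}\label{diff}
a_s-1=\frac\sigma{|P|}-\frac1{|I|}.
\end{equation}
This is a nonnegative multiple of $1/|I|$. Since $\alpha\to0$, we have $\chi=2$, and only three configurations are possible.

If there is a second wild point, it is the only other ramified point. If there are two tame points, they are the only others and both have order $2$. In these two cases $\alpha$ is a sum of at most two numbers of the form (\ref{diff}). Since $\alpha>0$, we get $\alpha\geq cm^{-4}$. This contradicts (\ref{small}).

In the remaining case there is at most one other point, and it is tame. Let $e\leq2m$ be the order of its inertia group, with $e=1$ if there is no such point. Then
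$$0<\alpha=\frac\sigma{|P|}-\frac1e-\frac1{|I|}.$$
So $\alpha\geq1/(e|I|)$, and (\ref{small}) forces $|I|\geq cm^4$. By Lemma \ref{inertia}, $|P|=O(m^2)$. But $\sigma/|P|-1/e$ is a positive multiple of $1/(e|P|)$. Hence
$$\alpha\geq\frac1{e|P|}-\frac1{|I|}\geq cm^{-3}-O(m^{-4}).$$
This again contradicts (\ref{small}). \qed

\section{Proof of Theorem \ref{examples}}

Let $f(x)=x^{q+1}+x^3$, and let $\mathrm{FT}$ be the Fourier transform for the nontrivial character $\psi$ of $\mathbb F_p$. Let $\mathcal G$ be an irreducible middle extension sheaf on $\mathbb A^1$ whose slopes at infinity all exceed $1$. Then $\mathrm{FT}(\mathcal G)$ is an irreducible lisse sheaf on $\mathbb A^1$ (\cite[Chapter 8]{K1}). It has the same index of rigidity $\chi(\mathbb P^1,j_*\mathcal End)$ as $\mathcal G$ (\cite[3.0.2]{K3}). A sheaf of rank one has index $2$, and an irreducible sheaf of index $2$ is rigid (\cite[5.0.2]{K3}).

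By the K\"unneth formula, $\mathcal F\otimes\mathcal F$ is the sheaf on the $t$-line given by $H^2_c$ of the $(x,y)$-plane with coefficients in $\mathcal L_{\psi(f(x)+f(y)+t(x+y))}$. As in the classical formula for the square of the Airy function, substitute $x=s+w$ and $y=s-w$. Since $q$ is a power of $p$,
$$f(s+w)+f(s-w)=2f(s)+2v^{(q+1)/2}+6sv,\qquad v=w^2.$$
Push forward along $w\mapsto v$, and then along $v$ and $s$. We obtain
$$\mathcal F\otimes\mathcal F\cong\bigoplus_{\pm}\ [2]^*\mathrm{FT}\big(\mathcal L_{\psi(2f)}\otimes[6]^*\mathrm{FT}(\mathcal M_\pm)\big).$$
Here $[a]$ is multiplication by $a$, and $\mathcal M_+=\mathcal L_{\psi(2v^{(q+1)/2})}$. The sheaf $\mathcal M_-$ is the twist of $\mathcal M_+$ by the quadratic Kummer sheaf, extended by zero.

The sheaves $\mathcal M_\pm$ have rank one and slope $(q+1)/2$ at infinity. By stationary phase, the slopes of $\mathrm{FT}(\mathcal M_\pm)$ are at most $(q+1)/(q-1)$. After the twist by $\mathcal L_{\psi(2f)}$, all slopes equal $q+1$. So both summands above are irreducible of index $2$. Since there are only two of them, they are $\mathrm{Sym}^2\mathcal F$ and $\wedge^2\mathcal F$.

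It remains to determine the monodromy group $G$ of $\mathcal F$. It is reductive, and it is irreducible on the symmetric and exterior squares. By Larsen's alternative \cite[1.1.6]{K4}, such a group either contains $\mathrm{SL}_q$ or is finite modulo scalars.

Suppose $G$ is finite modulo scalars. The sheaf $\mathcal F$ is defined over $\mathbb F_p$ and is pure of weight $1$. The Frobenius at $t=0$ normalizes the irreducible group $G$, so some power of it is scalar. Hence its $q$ eigenvalues all have the same $p$-adic valuation. Their product $\Delta$ lies in $\mathbb Z[\zeta_p]$ and satisfies $\Delta\overline\Delta=p^q$. This ring has only one prime above $p$. So, with $\mathrm{ord}(p)=1$, every eigenvalue has valuation $1/2$. It follows that the sum
$$\sum_{x\in\mathbb F_p}\psi(f(x))=\sum_{x\in\mathbb F_p}\psi(x^3+x^2),$$
which is minus the trace of Frobenius, has valuation at least $1/2$.

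Let $\pi=\psi(1)-1$, which has valuation $1/(p-1)$. Modulo $p$, the sum equals
$$\sum_{k=0}^{p-2}\pi^k\sum_{x\in\mathbb F_p}\binom{x^3+x^2}k.$$
The inner sum vanishes modulo $p$ when $3k<p-1$. For $k=\lceil(p-1)/3\rceil$, it is $-1/k!$ times the coefficient of $x^{p-1}$ in $(x^3+x^2)^k$. This coefficient is $1$ if $p\equiv1\pmod3$, and $\binom k2$ if $p\equiv2\pmod3$. It is prime to $p$ in both cases. So the sum has valuation $k/(p-1)$, which is less than $1/2$ for $p\geq7$. This contradiction shows that $G$ contains $\mathrm{SL}_q$. \qed

\end{document}
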